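# Counterexamples to Viana's conjecture on SRB measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Viana conjectured that a smooth map with only non-zero Lyapunov exponents at Lebesgue almost every point has an SRB measure. We disprove this. Every closed connected manifold of dimension at least three carries a $C^\infty$ diffeomorphism whose exponents exist almost everywhere and are non-zero, with both signs, but which has no physical measure and no measure satisfying Pesin's entropy formula. Dimension three is optimal for this statement. We obtain the same conclusion for local diffeomorphisms of $\mathbb T^3$ with all exponents positive, and for surface diffeomorphisms with both exponents negative.

## 1. Introduction

In his 1998 ICM address, Viana [V] proposed the following.

> **Conjecture.** If a smooth map has only non-zero Lyapunov exponents at Lebesgue almost every point, then it admits some SRB measure.

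"SRB measure" can mean a physical measure, that is, one whose basin has positive volume. It can also mean a measure with absolutely continuous conditionals on unstable manifolds. We show that the conjecture is false with either meaning.

### Previous results

Keller [Ke] proved that a positive exponent gives an absolutely continuous invariant probability for S-unimodal maps. Burguet [Bu] and Buzzi–Crovisier–Sarig [BCS] proved that a $C^\infty$ surface diffeomorphism with a positive exponent on a set of positive area has an SRB measure.

In higher dimensions, the known existence theorems assume more than non-zero exponents.

* Alves–Bonatti–Viana [ABV] and Alves–Dias–Luzzatto–Pinheiro [ADLP] assume non-uniform expansion, a condition on Birkhoff averages of $\log\|Df^{-1}\|$. Whether positive exponents suffice for local diffeomorphisms is stated as a separate conjecture in [Pi].
* The criteria of [CDP, CLP, BO] assume effective hyperbolicity or recurrence to Pesin sets.
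* Bai–Lin–Tian [BLT] treat continuous invariant splittings $E\oplus F$. They assume that Birkhoff averages of $\min\{-\log\|(Df^p|_F)^{-1}\|,\,-\log\|Df^p|_E\|\}$ under $f^p$ are positive for some block length $p$.
* Ben Ovadia–Burguet [BOB] prove a version of the conjecture for $C^\infty$ diffeomorphisms in every dimension. They use modified exponents, also defined through averages over blocks of fixed length.

The theorem of Araújo [Ar], that negative exponents force a sink, likewise has block averages as its hypothesis. For the Lyapunov exponents themselves, the conjecture remained open.

### Results

Let $F$ be a $C^\infty$ local diffeomorphism of a compact $d$-manifold into itself. Call a point $p$ *regular, with exponents* $\lambda_1\ge\dots\ge\lambda_d$, if the singular values of the derivative satisfy
$$\lim_{n\to+\infty}\tfrac1n\log s_i(D_pF^n)=\lambda_i\qquad(1\le i\le d).$$
Then $\lim\frac1n\log\|D_pF^nv\|$ exists for every $v\ne0$ and is one of the $\lambda_i$ [R2, §1]. As in [Bu, BCS, Pi], exponents refer to forward time.

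Call $p$ *historic* if the measures $\frac1n\sum_{t<n}\delta_{F^tp}$ do not converge. We say that $F$ has **property (N)** if:

* **(N1)** Lebesgue almost every point is historic;
* **(N2)** every invariant probability $m$ satisfies $h_m(F)<\int\sum_i\max(\lambda_i,0)\,dm$.

By (N1), there is no physical measure and no absolutely continuous invariant probability. By (N2) and [LS], such a diffeomorphism has no measure with absolutely continuous unstable conditionals, hyperbolic or not.

**Theorem A.** *Every closed connected manifold of dimension $d\ge3$ carries a $C^\infty$ diffeomorphism with property (N) for which Lebesgue almost every point is regular, with constant exponents $\lambda_1>0>\lambda_2\ge\dots\ge\lambda_d$.*

By [Bu, BCS], this is impossible for $d=2$.

**Theorem B.** *For every $d\ge3$ there is a $C^\infty$ local diffeomorphism of $\mathbb T^d$ with property (N) for which Lebesgue almost every point is regular, with constant exponents that are all positive.*

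**Theorem C.** *Every closed connected surface carries a $C^\infty$ diffeomorphism with property (N) for which Lebesgue almost every point is regular, with constant exponents $\lambda_1=\lambda_2<0$.*

Property (N) passes from $F$ to any product $F\times F'$, by subadditivity of entropy and Ruelle's inequality for $F'$. Multiplying the map of Theorem C by a strong linear Anosov map gives the following.

**Corollary D.** *There is a $C^\infty$ diffeomorphism of $\mathbb T^4$ with property (N) and a constant dominated splitting $E^{cs}\oplus E^u$, such that $E^u$ is uniformly expanded and all exponents along $E^{cs}$ are negative almost everywhere.*

Thus the block averages in [BLT, BOB] cannot be replaced by Lyapunov exponents, even under domination.

### Method

Typical orbits of our maps pass through stages $k=1,2,\dots$ of length comparable to $k^2$. Between stages the coordinate directions are permuted, which averages the exponents. The permutations occur at times of density zero, so invariant measures and block averages do not detect them.

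Averaging exponents by exchanging directions goes back to Mañé and Bochi [Bo]. Wandering domains that follow prescribed itineraries are due to Colli–Vargas [CV]; see also [KS, BeBi]. Anti-diagonal return maps appear in [GGS, KLNS]. Those wandering-domain constructions describe an open set of orbits. To refute the conjecture, one must control almost every orbit and exclude SRB measures everywhere.

Section 2 constructs a planar map for which this global control is possible. Sections 3–5 add a third coordinate, coupled to the first two by infinitely flat terms, which produces positive exponents.

### Standard facts

Besides Ruelle's inequality [R1], we use the following.

**(F1)** If an ergodic hyperbolic measure of a $C^2$ diffeomorphism satisfies Pesin's entropy formula, then it is physical [LY, PS].

**(F2)** Let $m$ be an ergodic measure of a smooth skew product with one-dimensional fibres, let $\nu$ be its projection, and let $\lambda$ be its fibre exponent. Then $h_m\le h_\nu+\max(\lambda,0)$. This is the Abramov–Rokhlin formula combined with the fibrewise Ruelle inequality [BB].

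**(F3)** Two orientation-preserving embeddings of a closed $d$-ball into a connected oriented $d$-manifold without boundary differ by a compactly supported diffeomorphism [H, Ch. 8]. The same holds for a box, since embeddings of a box extend to a slightly larger smooth convex body.

**(F4)** A transitive hyperbolic attractor of a $C^2$ diffeomorphism, with SRB measure $m$, has a neighbourhood $U$ with the following property. For continuous $\varphi$ and $\eta>0$, the volume of $\{p\in U:|\frac1nS_n\varphi(p)-\int\varphi\,dm|\ge\eta\}$ decays exponentially in $n$ [Y]. Here $S_n\varphi$ is the Birkhoff sum.

**Lemma 1.** *Let $F$ be an orientation-preserving $C^\infty$ embedding of a box $K\subset\mathbb R^d$ into its interior, and let $M$ be a closed connected $d$-manifold. One can embed $K$ in $M$ and extend $F$ to a diffeomorphism of $M$ so that almost every orbit enters $K$. Every other orbit converges to one of finitely many hyperbolic fixed points, none of which is a sink. In particular, property (N) passes to the extension.*

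*Proof.* Take a Morse function with a single local minimum, and let $\phi$ be the time-one map of its downward gradient flow. Choose the metric so that $\phi$ is a contracting homothety in a chart at the minimum. Place a scaled copy of $K$ in this chart, centred at the minimum.

By (F3), there is a diffeomorphism $H$ supported in $\operatorname{int}K$ with $H\circ\phi=F$ on $K$. The orbits of $H\circ\phi$ agree with those of $\phi$ until they enter $K$. ∎

## 2. The planar map

### 2.1. Construction

Set $\sigma=100$, $R=[-100,100]\times[-20,20]$ and $\gamma_k=\frac12\sigma^{-2k-5}$ for $k\ge0$. Divide $[-100,100]$ into
$$S=[-100,\,1+\gamma_0),\qquad Z_j=[20j-\tfrac45,\ 20j+\tfrac45]\quad(j=1,2,3),$$
and the remainder $T$. Put $Z=Z_1\cup Z_2\cup Z_3$.

The set $S$ is the disjoint union of $\{0\}$, the *gaps*
$$G_0=(1,1+\gamma_0),\qquad G_k=\{\sigma^{-k}<|x|<\sigma^{-k}+\gamma_k\}\quad(k\ge1),$$
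and the *plateaus*
$$\Pi_1=\{x\in[-100,1]:|x|\ge\sigma^{-1}+\gamma_1\},\qquad \Pi_k=\{\sigma^{-k}+\gamma_k\le|x|\le\sigma^{1-k}\}\quad(k\ge2).$$

**Words.** Fix integers $\ell_k$ with $k^{3/2}\le\ell_k\le k^2$. For $j!\le k<(j+1)!$, let $\iota_k=3$ if $j$ is even and $\iota_k=1$ if $j$ is odd. For $k\ge1$ define the word
$$w_k=\underbrace{2\cdots2}_{\ell_k}\ \underbrace{\iota_k\cdots\iota_k}_{k^2}\ \underbrace{1\cdots1}_{k^2},\qquad n_k=|w_k|\le3k^2.$$

The affine map $P_j(x)=(-1)^j\sigma(x-20j)$ sends $Z_j$ onto $[-80,80]$. Let $v_k$ be the point that these maps, applied in the order given by $w_k$, send to $50\sigma^{-k-1}$.

Also let $w_0$ be the empty word, with $n_0=0$ and $v_0=90$. Let $w_\infty=222\cdots$, with $n_\infty=\infty$, and let $v_\infty$ be the fixed point of $P_2$.

**The function $P$.** On $(0,1)$ let $\vartheta(t)=(1+e^{1/t-1/(1-t)})^{-1}$. This function increases from $0$ to $1$, is flat at both ends, and satisfies $\vartheta'\ge\min(\vartheta,1-\vartheta)$. Define $P$ on $S$ by $P(0)=v_\infty$, by $P=v_k$ on $\Pi_k$, and by
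$$P(x)=v_{k+1}+(v_k-v_{k+1})\,\vartheta\big((|x|-\sigma^{-k})/\gamma_k\big)\qquad(x\in G_k).$$

Since $|v_k-v_\infty|\le200\sigma^{-\ell_k}$, the $r$-th derivative of $P$ on $G_k$ is $O_r(\sigma^{-k^{3/2}}\gamma_k^{-r})$. This tends to zero as $k\to\infty$, so $P$ is $C^\infty$.

For $x\in G_k$ put $\delta(x)=\operatorname{dist}(P(x),\{v_k,v_{k+1}\})$. Then $|P'|\ge\delta/\gamma_k$, and on any closed subinterval of $G_k$ the minimum of $\delta$ is attained at an endpoint. So for $x,\tilde x$ in one component of $G_k$,
$$|P(x)-P(\tilde x)|\ge\gamma_k^{-1}\min\{\delta(x),\delta(\tilde x)\}\,|x-\tilde x|.\tag{1}$$

Extend $P$ smoothly to $[-100,100]$ with $P=P_j$ on $Z_j$ and $80\le|P|\le90$ on $T$. This is possible because $v_0=90$ and the slopes on $Z_1,Z_2,Z_3$ have signs $-,+,-$. To the right of $Z_3$ we have $P\le-80$.

**The embedding.** Choose a smooth function $Q\le13$ such that:

* $Q(x)=-10+x/\sigma$ on $S$;
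* $Q$ takes the constant values $Q_1=0$, $Q_2=10$, $Q_3=12$ on $Z_1,Z_2,Z_3$;
* $Q'>0$ outside $Z$.

Then $\Gamma=(P,Q)$ is an embedded arc. By a partition of unity, choose a smooth vector field $N$ along it with $\det(\Gamma',N)>0$, with $N=(-1,0)$ on $S$, and with $N=(0,(-1)^j)$ on $Z_j$. Define
$$f(x,y)=\Gamma(x)+byN(x),\qquad b=\sigma^{-\kappa}.$$

For every sufficiently large integer $\kappa\ge20$, the map $f$ is an orientation-preserving embedding of $R$ into its interior, with $|\det Df|<1$ and $\|byN\|\le1$. Fix any such $\kappa$. Explicitly,
$$f(x,y)=\begin{cases}(P(x)-by,\ -10+x/\sigma),&x\in S,\\ (P_j(x),\ Q_j+(-1)^jby),&x\in Z_j.\end{cases}\tag{2}$$

### 2.2. Capture

Put
$$\varepsilon_k=\sigma^{-n_k-k-1},\qquad B_k=\{(x,y)\in R:\ x\in\Pi_k,\ |by|\le\varepsilon_k\}.$$
Note that $B_1=\Pi_1\times[-20,20]$.

For later use we allow some errors in orbits. A *chain* is a sequence $(x_t,y_t)_{t\ge0}$ in $R$ with $(x_{t+1},y_{t+1})=f(x_t,y_t)$, except that:

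* (i) if $x_t\in\Pi_k$, then $x_{t+1}$ may be changed by at most $\varepsilon_k/10$;
* (ii) if $x_t\in Z_2$, then $y_{t+1}$ may be any number in $[9,13]$.

A chain *reads* the letter $j$ when $x_t\in Z_j$. It is *captured* if it meets some $B_k$.

**Lemma 2.** *Let $(x_t,y_t)$ be a chain.*

(a) *If $x_0\in T\cup\Pi_1$, the chain is captured.*

(b) *If $1\le k<\infty$ and $|x_0-v_k|\le2\varepsilon_k$, the chain reads $w_k$ and arrives in $B_{k+1}$, with $\sigma^{k+1}x_{n_k}\in[48,52]$ and $|y_{n_k}|<1$.*

(c) *If $0\le k\le\infty$ and $\sigma^i|x_0-v_k|\in[5,15]$ for an integer $i\ge1$, the chain is captured.*

*Proof.* (a) If $x_0\in T$ then $|x_1|\ge79$. If moreover $x_1>0$, then $x_2\le-79$. In every case the chain meets $B_1$.

For (b) and (c), let $e=|x_0-v_k|$. For $t<n_k$ we have $|P^{t+1}v_k|\le61$, so $P^tv_k$ is within $0.61$ of the centre of its interval $Z_j$. By induction we obtain:

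$(\ast)$ If $t<n_k$ and $\sigma^te\le0.15$, the chain reads the first $t+1$ letters of $w_k$, and $|x_{t+1}-P^{t+1}v_k|=\sigma^{t+1}e$.

If the chain reads all of $w_k$, with $1\le k<\infty$, then the final $k^2$ letters give
$$|by_{n_k}|\le20b^{k^2+1}\le\sigma^{-20k^2}\le\varepsilon_l\qquad(1\le l\le k+1).\tag{3}$$
Together with $(\ast)$, this proves (b).

In (c), the case $k=0$ follows from (a). For $k\ge1$, apply $(\ast)$ in three cases.

* If $i<n_k$, the distance from $x_i$ to one of $20,40,60$ lies in $[4,16]$. So $x_i\in T$.
* If $i=n_k$, then $|x_i|\in[4,16]$. So $x_i\in T\cup\Pi_1$.
* If $i>n_k$, then $x_{n_k}=50\sigma^{-k-1}\pm\sigma^{n_k}e$. With $l=\min(i-n_k,k+1)$ we get $\sigma^l|x_{n_k}|\in[4,65]$, so $x_{n_k}\in\Pi_l$. By (3), the chain is in $B_l$. ∎

By (2) and Lemma 2(b), a chain in $B_k$ makes one step from $S$, reads $w_k$, and arrives in $B_{k+1}$. We call these $n_k+1$ steps *stage $k$*. A captured chain runs through all later stages in order.

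**Captured chains are historic.** At the end of the stages $j!\le k<(j+1)!$, these stages account for a proportion $1-o(1)$ of the elapsed time. The frequency of the letter $3$ is then at least $\frac15-o(1)$ for even $j$, and is $o(1)$ for odd $j$. This frequency is the time average of a continuous function of $x$ equal to $1$ on $Z_3$ and to $0$ on $S\cup Z_1\cup Z_2$.

### 2.3. Almost every orbit is captured

By Lemma 2(a), an uncaptured chain has $x_t\in S\cup Z$ for all $t$. For a finite word $u$, let $r_k(u)$ be the length of the longest prefix of $u$ that is also a prefix of $w_k$ or of $w_{k+1}$.

**Lemma 3.** *Let $t'<t$ be consecutive visits of an uncaptured chain to $S$. Then $x_t$ lies in some gap $G_k$, and*
$$\delta(x_t)\ge b^{\,t-t'}/\sigma.\tag{4}$$
*If the chain next reads the word $u$ and then returns to $S$, then also*
$$\delta(x_t)\ge\sigma^{-r_k(u)-k-3}.\tag{5}$$

*Proof.* A step from $S$, $Z_2$ or $Z_3$ gives $|y|\in[9,13]$, and a step from $Z_1$ multiplies $|y|$ by $b$. Hence $|by_t|\in b^j[9,13]$ for some $1\le j\le t-t'$. Lemma 2(c), with $i=\kappa j$, therefore rules out
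$$|x_{t+1}-(v_l-by_t)|\le|by_t|/10\qquad\text{for every }0\le l\le\infty.$$

This excludes $x_t=0$. It also excludes $x_t\in\Pi_l$, because then $|by_t|>\varepsilon_l$, the chain being outside $B_l$. Thus $x_t\in G_k$ for some $k$, and $\delta(x_t)>|by_t|/10$. This gives (4).

Choose $l\in\{k,k+1\}$ with $\delta(x_t)=|P(x_t)-v_l|$. Then $|x_{t+1}-v_l|\le11\delta(x_t)$. Put $r=r_k(u)$ and suppose that (5) fails. Then $|x_{t+1}-v_l|<\sigma^{-r-l-1}$.

If $r<n_l$, then $(\ast)$ shows that $u$ begins with the first $r+1$ letters of $w_l$, contrary to the definition of $r$. If $r\ge n_l$, the chain is captured, by Lemma 2(a) when $l=0$ and by Lemma 2(b) otherwise. ∎

**Proposition 4.** *Almost every $f$-orbit in $R$ is captured, and $f$ has property (N).*

*Proof.* An uncaptured orbit with finitely many visits to $S$ eventually has its $x$-coordinate in the null Cantor set $\bigcap_nP^{-n}Z$. Such orbits form a null set.

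Now consider uncaptured orbits with infinitely many visits to $S$. Let $\Sigma$ be the Borel set of their positions at the second and later visits. It suffices to show that $\Sigma$ is null.

For a point of $\Sigma$, let $(X_i,Y_i)$, $i\ge0$, be its successive visits to $S$, starting with the point itself. Its $i$-th *symbol* consists of the component of the gap $G_{k_i}$ containing $X_i$ and the word $u_i$ read before the next visit. Put
$$E(k,u)=\sigma^{|u|-r_k(u)+k+2}\ge\sigma^2.$$

Take two points of $\Sigma$ on one horizontal line with the same first $n$ symbols. Write $\Delta$ for the difference between corresponding quantities, and let $\delta_i$ be the smaller of the two values $\delta(X_i)$. We claim that, for $i<n$,
$$b|\Delta Y_i|\le\delta_i|\Delta X_i|,\qquad|\Delta X_{i+1}|\ge E(k_i,u_i)\,|\Delta X_i|.\tag{6}$$

The first inequality holds for $i=0$. If it holds for $i$, then (1), (2) and (5) give
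$$|\Delta X_{i+1}|=\sigma^{|u_i|}\,|\Delta P(X_i)-b\Delta Y_i|\ge\sigma^{|u_i|}\delta_i(\gamma_{k_i}^{-1}-1)|\Delta X_i|\ge E(k_i,u_i)|\Delta X_i|.$$
Next, (2) and (4) give
$$b|\Delta Y_{i+1}|=\sigma^{-1}b^{|u_i|+1}|\Delta X_i|\le\delta_{i+1}|\Delta X_{i+1}|.$$
This proves (6).

Each word $u$ is a prefix of $w_k$ or $w_{k+1}$ followed by $|u|-r_k(u)$ further letters. Summing over all symbols, we get
$$\sum\frac1{E(k,u)}\le\sum_{k\ge0}2(n_k+n_{k+1}+2)\,\sigma^{-k-2}\sum_{j\ge0}(3/\sigma)^j<\frac12.$$
By (6), every horizontal slice of $\Sigma$ is covered by sets whose diameters add up to at most $200\cdot2^{-n}$. Since $n$ is arbitrary, $\Sigma$ is null. This proves the first assertion and (N1).

By ergodic decomposition, it is enough to check (N2) for an ergodic measure $\nu$. Captured orbits are historic, so $\nu$-almost every orbit is uncaptured.

If $\nu\{x\in S\}=0$, horizontal vectors are multiplied by $\pm\sigma$ at every step. Otherwise visits to $S$ have positive frequency. The proof of (6), applied to an initially horizontal tangent vector, shows that its $x$-component grows by a factor of at least $\sigma^2$ from each visit to the next. In both cases $\lambda_1(\nu)>0$. Also $\lambda_2(\nu)<0$, since $|\det Df|<1$.

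If $h_\nu(f)=\lambda_1(\nu)$, then (F1), applied to the extension from Lemma 1, makes $\nu$ physical. This contradicts (N1). Hence $h_\nu(f)<\lambda_1(\nu)$. ∎

### 2.4. Exponents, and the proof of Theorem C

By (2), the derivative of stage $k$ is
$$(\dot x,\dot y)\mapsto(\alpha_k\dot y,\ \beta_k\dot x),\qquad|\alpha_k|=b\sigma^{n_k},\quad|\beta_k|=b^{n_k}/\sigma.\tag{7}$$
The signs of $\alpha_k$ and $\beta_k$ depend only on $w_k$.

We use two elementary observations in all three theorems.

**(O1)** Stage $k$ has length $O(k^2)$ and begins at a time comparable to $k^3$. So regularity can be checked at the beginnings of stages, or of every third stage. At the beginning of stage $k$ we may change the norm by a factor $e^{O(k^2)}$.

**(O2)** Let $k$ run through an arithmetic progression. Suppose that matrices $A_k$ permute the coordinate axes by one fixed cycle of full length, stretching the $i$-th axis by $e^{(a_i+o(1))k^2}$. Then every singular value of their product is $\exp\big((\bar a+o(1))\sum k^2\big)$, where $\bar a$ is the mean of the $a_i$. Indeed, the product also permutes the axes, and each axis receives the factors in rotation.

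*Proof of Theorem C.* Take $\ell_k=k^2$. By (7), (O1) and (O2), every captured point is regular, and both its exponents equal $\frac12\log(\sigma b)<0$. Apply Proposition 4 and Lemma 1. ∎

## 3. Adding a third coordinate

Let $J$ be $[-2,2]$ or $\mathbb R/\mathbb Z$. Consider a smooth skew product
$$F_0(x,y,z)=\big(f(x,y),\ \zeta_{x,y}(z)\big),\qquad\zeta_{x,y}'>0,$$
mapping $R\times J$ into its interior.

**Lemma 5.** *Let $F$ be a $C^\infty$ local diffeomorphism of $R\times J$ into its interior. Assume:*

* *(E1) every $F$-orbit projects to a chain;*
* *(E2) if this chain is uncaptured, then either $x_t=v_\infty$ for all large $t$, or $F=F_0$ near the $t$-th point of the orbit for all large $t$.*

*Then almost every orbit is captured, and $F$ has property (N).*

*Proof.* By (E2), an uncaptured orbit eventually lies in $\{x=v_\infty\}$ or over an uncaptured $f$-orbit. Both sets are null, and so are their preimages under iterates of $F$. This gives the first assertion and (N1).

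Let $m$ be ergodic. Then $m$-almost every orbit is uncaptured. By (E1), the surface $\{x=v_\infty\}$ is forward invariant, with normal exponent $\log\sigma>0$. If it carries $m$, then Ruelle's inequality on this surface gives (N2).

Otherwise (E2) shows that $F=F_0$ near $m$-almost every point. So $m$ is $F_0$-invariant, with the same entropy and exponents. Now (N2) follows from (F2) and Proposition 4. ∎

**Flat couplings.** Choose cutoff functions $\psi$ and $\psi^*$ with values in $[0,1]$ as follows. The function $\psi$ is supported in $(40,60)$ and equals $1$ near $[48,52]$. The function $\psi^*(y,z)$ vanishes near the boundary of $[-20,20]\times J$. It equals $1$ near $\{|y|\le1\}$ if $J$ is the circle, and near $\{|y|,|z|\le1\}$ if $J$ is the interval.

Let $V_k:R\times J\to\mathbb R^2$ be smooth maps such that, for all large $k$,
$$\|V_k\|_{C^r}=O_r\big(2^{-k^{3/2}}\big)\ \text{ for each }r,\qquad|\text{first component of }V_k|\le\varepsilon_k.\tag{8}$$
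Define
$$\Psi(x,y,z)=(x,y,z)+\sum_{k\ge k_0}\psi(\sigma^kx)\,\psi^*(y,z)\,\big(0,V_k(x,y,z)\big).\tag{9}$$

The $k$-th term has $C^r$ norm $O_r(\sigma^{rk}2^{-k^{3/2}})$. So for large $k_0$ the map $\Psi$ is a $C^\infty$ diffeomorphism, equal to the identity near the boundary. It has three further properties.

* Orbits of $F_0\circ\Psi$ project to chains, with errors of type (i) only.
* $\Psi$ is the identity near each point with $x\in Z\cup\bigcup_kG_k$. By Lemma 3, an uncaptured chain eventually stays in this set.
* At the beginning of a late stage $k$ of a captured orbit, $\Psi$ is locally $\mathrm{id}+(0,V_k)$, by Lemma 2(b). When $J$ is the interval, this requires $|z|\le1$.

**Random parameters.** Our maps $V_k$ will depend on independent random parameters, with (8) holding uniformly. An orbit starting in $B_j\times J$ uses $V_k$ only once, at the beginning of stage $k$.

We will prove that each fixed point of each set $B_j\times J$, meaning a point chosen independently of the parameters, is almost surely regular with the desired exponents. By Fubini's theorem, some choice of parameters then works for almost every point of every $B_j\times J$. By Lemma 5, it works for almost every point of $R\times J$.

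## 4. Proof of Theorem B

It suffices to treat $d=3$ and then multiply by a linear expanding map.

Take $\ell_k=k^2$ if $k\equiv2\pmod3$, and $\ell_k=\lceil k^{3/2}\rceil$ otherwise. Construct $f$ and extend it to $\mathbb T^2$ by Lemma 1. Then fix an integer
$$L>64(\sigma b)^{-7}.$$

**The skew product.** Let $I=[-\frac14,\frac14]\subset J=\mathbb R/\mathbb Z$. Choose a smooth covering $\zeta$ of degree $L$, with $\zeta'>0$, such that $\zeta(z)=z/2$ on $I$ and $\zeta'\ge2L$ on $\zeta^{-1}(J\setminus I)$. The preimage of a subset of $J\setminus I$ lies in $J\setminus I$ and has at most half its measure. Hence
$$\operatorname{Leb}\{z:\zeta^k(z)\notin I\}\le2^{-k}.\tag{10}$$

For $(x,y)\in R$, let $\zeta_{x,y}=\zeta$ if $x\in Z_1\cup Z_3$, and let $\zeta_{x,y}(z)=Lz$ if $x\in\overline S\cup Z_2$. Elsewhere on $\mathbb T^2$, interpolate smoothly by convex combinations of the lifts. This defines a local diffeomorphism $F_0$ of $\mathbb T^3$.

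Stage $k$ acts on the fibre by
$$z\mapsto\zeta^{2k^2}(L^{\ell_k+1}z).$$
For $k\not\equiv2\pmod 3$ and $L^{\ell_k+1}|z|<\frac14$, this is multiplication by
$$\omega_k:=L^{\ell_k+1}4^{-k^2}=4^{-k^2+o(k^2)}.\tag{11}$$

**The couplings.** Choose a smooth function $h:J\to[-1,1]$ with $h(z)=z$ on $I$. For $k\equiv0\pmod3$ put
$$q_k=\varepsilon_k,\qquad q_{k+1}=-\frac{\omega_k}{\alpha_kq_k},\qquad q_{k+2}=\frac{q_k\alpha_k\beta_{k+1}}{\omega_k\omega_{k+1}},$$
and
$$V_k=(q_kh(z),\,0),\qquad V_{k+1}=(0,\,q_{k+1}x),\qquad V_{k+2}=\big(q_{k+2}h(z),\ L^{-\ell_{k+2}-1}\tau_{k+2}\big).$$
The parameters $\tau_j$ are independent and uniform in $[0,1]$.

We have $|q_{k+1}|=4^{-k^2+o(k^2)}$ and $|q_{k+2}|=(16b^2)^{k^2+o(k^2)}$, so (8) holds. Extend $\Psi$ by the identity and set $F=F_0\circ\Psi$.

Lemma 5 applies on $R\times J$, which almost every orbit enters. An ergodic measure not carried by $R\times J$ lives on the circle over a fixed point with an expanding direction. It satisfies (N2) by (F2). Thus $F$ has property (N).

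**Control of the fibre coordinate.** Fix a point of $B_j\times J$, and consider a late stage $k\equiv2\pmod 3$. The state at its beginning is independent of $\tau_k$. After the coupling and the multiplication by $L^{\ell_k+1}$, the fibre coordinate is therefore uniformly distributed.

By (10) and the Borel–Cantelli lemma, almost surely it then enters $I$ within $k$ steps, for all large such $k$. In that case the stage ends with $|z|\le2^{-k^2}$, and its fibre derivative is
$$\omega_k=(L/4)^{k^2}e^{O(k)}\qquad(k\equiv2\bmod 3).\tag{12}$$

In each of the next two stages, $|z|$ is exponentially small in $k^2$ after the coupling, whereas the factor $L^{\ell+1}$ is $e^{o(k^2)}$. So (11) applies to both stages. In particular, every late stage begins with $z$ in the interior of $I$, where $h'=1$.

**The derivative.** Let $k\equiv0\pmod 3$ be large. Follow a tangent vector $(\dot x,\dot y,\dot z)$ from the beginning of stage $k$.

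After stage $k$ it is
$$\big(\alpha_k(\dot y+q_k\dot z),\ \ \beta_k\dot x,\ \ \omega_k\dot z\big).$$
The coupling $V_{k+1}$ changes the third entry to $-\omega_k\dot y/q_k$. So after stage $k+1$ the vector is
$$\big(\alpha_{k+1}\beta_k\dot x,\ \ \beta_{k+1}\alpha_k(\dot y+q_k\dot z),\ \ -\omega_{k+1}\omega_k\dot y/q_k\big).$$
The coupling $V_{k+2}$ cancels the $\dot y$ term in the second entry. So after stage $k+2$ the vector is
$$\big(\alpha_{k+2}\beta_{k+1}\alpha_kq_k\,\dot z,\ \ \beta_{k+2}\alpha_{k+1}\beta_k\,\dot x,\ \ -\omega_{k+2}\omega_{k+1}\omega_kq_k^{-1}\,\dot y\big).$$

This map permutes the three axes cyclically, and each factor has the form required in (O2). By (7), (11) and (12), its determinant has modulus
$$\big(L(\sigma b)^7/64\big)^{k^2}e^{o(k^2)}.$$
The three stages take $(7+o(1))k^2$ steps. By (O1) and (O2), the point is regular and all three exponents equal
$$\frac1{21}\log\frac{L(\sigma b)^7}{64}>0.$$
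The Fubini argument of Section 3 completes the proof. ∎

## 5. Proof of Theorem A

For a diffeomorphism we cannot expand a circle fibre. Instead we let the pair $(y,z)$ follow a Plykin attractor while the letters $2$ are read. A flat push sends captured orbits to this attractor, while uncaptured orbits are kept away from it.

### 5.1. Constants and fibre maps

Fix a Plykin map $\mathcal P$ [KH, §17.2]. This is an orientation-preserving $C^\infty$ embedding of a closed disc into its interior, with a transitive hyperbolic attractor whose basin is open and dense. Let $\chi>0>\chi'$ be the exponents of its SRB measure. Choose $\mu\in(0,1)$ with
$$a:=\chi+2\log\mu>0.$$
Take $\ell_k=k^2$. In the construction of $f$, take $b$ so small that
$$c:=\tfrac12(3\log\sigma+2\log b+\chi')<\chi'-\chi.\tag{13}$$

Let $J=[-2,2]$. Choose a smooth map $\zeta:J\to\operatorname{int}J$ with $\zeta'>0$, such that $\zeta(z)=2z$ on $[-\frac14,\frac14]$, $\zeta(z)>z$ on $(0,1)$, and $\zeta(z)=(z+1)/2$ near $1$. Define
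$$\zeta_{x,y}(z)=\begin{cases}\mu z,&x\in\overline S\cup Z_1\cup Z_3,\\ \zeta(z),&x\in Z_2,\ P_2(x)\in Z_2,\\ z/4-1,&x\in Z_2,\ P_2(x)\in\overline S\cup Z_1\cup Z_3.\end{cases}$$
These three sets of $x$ are closed and disjoint. Interpolate between them by convex combinations. The resulting skew product $F_0$ is an embedding and preserves $\{z\le0\}$.

### 5.2. Inserting the attractor

The map $g_0(y,z)=(10+by,\zeta(z))$ has a sink at $(y_*,1)$, where $y_*=10/(1-b)$. Let $\mathcal D$ be a closed round disc centred at this sink, of radius less than $\frac14$, on which $g_0$ is affine. Then $g_0(\mathcal D)\subset\operatorname{int}\mathcal D$.

**Lemma 6.** *There are a diffeomorphism $H$ compactly supported in $\operatorname{int}\mathcal D$, a number $z_*\in(0,\frac14)$, and a neighbourhood $W$ of $p_*=(y_*,z_*)$ such that $g=H\circ g_0$ has the following property. For each $\eta>0$, outside a subset of $W$ whose area is exponentially small in $n$,*
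$$\|Dg^n\|\le e^{(\chi+\eta)n},\qquad|\langle Dg^n\partial_z,\partial_z\rangle|\ge e^{(\chi-\eta)n},\qquad\big|\log|\det Dg^n|-(\chi+\chi')n\big|\le\eta n.$$

*Proof.* By (F3), choose $H$ so that $g|_{\mathcal D}$ is a rescaled copy of $\mathcal P$.

For every $z_*\in(0,\frac14)$, the $g_0$-orbit of $p_*$ converges to the sink. Choose $z_*$ so that this orbit avoids $\partial\mathcal D$, and let $t$ be its first entrance time to $\mathcal D$. Then $g^t(p_*)$ lies in the connected open set $A=\operatorname{int}\mathcal D\setminus g(\mathcal D)$.

The basin of the attractor meets $A$ and carries a continuous invariant stable line field $E^s$. Compose $H$ on the left with a diffeomorphism compactly supported in $A$, chosen so that $g^t(p_*)$ lies in the basin and $D_{p_*}g^t\partial_z$ is transverse to $E^s$. This does not change $g|_{\mathcal D}$. Both properties persist on a small compact neighbourhood $W$ of $p_*$, disjoint from $\mathcal D$.

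On the basin put $\varphi=\log|\det Dg|-\log\|Dg|_{E^s}\|$. By uniform hyperbolicity and transversality, both $\|Dg^n\|$ and $\|Dg^n\partial_z\|$ are comparable on $W$ to $\exp(S_{n-t}\varphi\circ g^t)$, uniformly in $n$. The SRB averages of $\varphi$ and $\log|\det Dg|$ are $\chi$ and $\chi+\chi'$. So (F4) gives the three estimates, but with $\|Dg^n\partial_z\|$ in place of the inner product.

To obtain the inner product, let $e_n(p)$ be the unit vector in the direction of $D_pg^n\partial_z$, and let $O_\theta$ be rotation by $\theta$. Since $|\cos\theta|^{-1/2}$ is integrable, Fubini's theorem gives an angle $\theta$ with
$$\sum_{n\ge1}n^{-2}\int_W|\langle O_\theta e_n(p),\partial_z\rangle|^{-1/2}\,dp<\infty.$$
By Markov's inequality, the set where $|\langle O_\theta e_n,\partial_z\rangle|<e^{-\eta n}$ has area $O(n^2e^{-\eta n/2})$.

Let $\rho$ be a diffeomorphism compactly supported in $\operatorname{int}\mathcal D$ that agrees near $g(\mathcal D)$ with rotation by $\theta$ about the centre of $\mathcal D$. Replace $g$ by $\rho g\rho^{-1}$. This map has the required form, with $H$ replaced by $\rho H(g_0\rho^{-1}g_0^{-1})$. On $W$, for $n>t$, the derivative $Dg^n$ is replaced by $O_\theta Dg^n$. All three estimates follow. ∎

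### 5.3. The diffeomorphism

By Smale's theorem [Sm], there is a smooth isotopy $H_s$ from $H_0=\mathrm{id}$ to $H_1=H$ supported in $\mathcal D$. Choose a smooth function $s(x)\in[0,1]$ equal to $1$ near $Z_2$ and to $0$ outside $[38,42]$. Put
$$\Phi(x,y,z)=\big(x,H_{s(x)}(y,z)\big).$$

Let $t_k=\lceil k^{3/2}\rceil$. Define $\Psi$ by (9), using the constant vectors
$$V_k=\big(\varepsilon_k\tau_k,\ \ \mu^{-1}2^{-t_k}(z_*+\tau_k'/k)\big),$$
where all $\tau_k,\tau_k'$ are independent and uniform in $[0,1]$. They satisfy (8). Set
$$F=\Phi\circ F_0\circ\Psi.$$
This is an orientation-preserving $C^\infty$ embedding of the box $R\times J$ into its interior.

We check the hypotheses of Lemma 5. The maps $\Phi\circ F_0$ and $F_0$ agree outside the compact set $F_0^{-1}([38,42]\times\mathcal D)$. This set lies in $\{x\in Z_2,\ z>0\}$. Indeed, writing $(x',y',z')=F_0(x,y,z)$:

* $x\in T$ gives $|x'|\ge79$;
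* $x\in S\cup Z_1\cup Z_3$ gives $|y'-10|>1$;
* $z\le0$ gives $z'\le0$.

So $\Phi$ introduces only errors of type (ii), and (E1) holds.

Along an uncaptured orbit, $\Psi$ is eventually locally the identity. If the orbit reads only finitely many letters $2$, then (E2) follows. If it eventually reads only $2$, then eventually $x_t=v_\infty$.

In the remaining case, it passes from $Z_2$ to $S\cup Z_1\cup Z_3$ at arbitrarily late times. Such a step makes $z$ negative. After a sufficiently late one, $z$ stays non-positive and $\Phi$ never acts again. So (E2) holds in every case.

By Lemma 5, for every choice of parameters, almost every orbit is captured and $F$ has property (N).

### 5.4. The derivative of one stage

Fix a point of $B_j\times J$, and let $(X_k,Y_k,z_k)$ be its position at the beginning of a late stage $k$. The last $2(k-1)^2$ steps of the preceding stage give $|z_k|\le2\mu^{2(k-1)^2}$.

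Stage $k$ acts on the coordinates $(y,z)$ as follows.

1. The first step produces $\big(-10+X_k/\sigma,\ \ \mu z_k+2^{-t_k}(z_*+\tau_k'/k)\big)$.
2. The next $k^2-1$ steps apply $g$.
3. The next step applies $(y,z)\mapsto(10+by,\ z/4-1)$.
4. The last $2k^2$ steps apply affine maps with linear part $\operatorname{diag}(-b,\mu)$.

The first $t_k$ applications of $g$ take place in $\{|z|<\frac14\}$, where $g$ is affine. They lead to the point
$$p_k=\Big(y_*+b^{t_k}\big(-10+X_k/\sigma-y_*\big),\ \ z_*+\tau_k'/k+2^{t_k}\mu z_k\Big).$$
We have $p_k\to p_*$ uniformly in the parameters, so $p_k\in W$ for large $k$.

Condition on all parameters other than $\tau_{k-1}$ and $\tau_k'$. Then $z_k$ and $Y_{k-1}$ are fixed, and
$$X_k=50\sigma^{-k}+\alpha_{k-1}(Y_{k-1}+\varepsilon_{k-1}\tau_{k-1}).$$
So $p_k$ is uniformly distributed on a rectangle with sides $b^{t_k+1}\sigma^{-k-1}$ and $1/k$. Its density is $e^{O(k^{3/2})}$.

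The exceptional set of Lemma 6, for $n=k^2-1-t_k$, has area exponentially small in $k^2$. By the Borel–Cantelli lemma, almost surely $p_k$ avoids it for all large $k$. We apply this for a sequence of values of $\eta$ tending to zero.

Let $M_k$ be the derivative of the map from $(X_k,z_k)$ to the value of $(y,z)$ after item 3. It equals $D_{p_k}g^n$ multiplied on both sides by diagonal matrices with entries $e^{o(k^2)}$. Hence, almost surely,
$$\|M_k\|\le e^{(\chi+o(1))k^2},\qquad|(M_k)_{22}|=e^{(\chi+o(1))k^2},\qquad|\det M_k|=e^{(\chi+\chi'+o(1))k^2}.\tag{14}$$
The derivative of stage $k$ is
$$\dot x'=\alpha_k\dot y,\qquad\binom{\dot y'}{\dot z'}=\begin{pmatrix}b^{2k^2}&0\\0&\mu^{2k^2}\end{pmatrix}M_k\binom{\dot x}{\dot z}.$$

### 5.5. The exponents

At the beginning of stage $k$, replace $\dot y$ by $\hat y=\sigma^{3k^2}e^{-ck^2}\dot y$, as (O1) permits. By the definitions of $a$ and $c$, the derivative $A_k$ of stage $k$ becomes
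$$\dot x'=\pm e^{(c+o(1))k^2}\hat y,\qquad\binom{\hat y'}{\dot z'}=\begin{pmatrix}e^{(c-\chi'+o(1))k^2}&0\\0&e^{(a-\chi)k^2}\end{pmatrix}M_k\binom{\dot x}{\dot z}.$$

*Determinant.* By (14), $|\det A_k|=e^{(a+2c+o(1))k^2}$.

*Inverse.* We have $\|M_k^{-1}\|=\|M_k\|/|\det M_k|\le e^{(-\chi'+o(1))k^2}$. By (13), $\chi-a<\chi'-c$. Hence $\|A_k^{-1}\|\le e^{(-c+o(1))k^2}$.

*Expansion.* Consider the cones
$$\mathcal C_k=\big\{\max(|\dot x|,|\hat y|)\le e^{-ak^2/2}|\dot z|\big\}.$$
For a vector in $\mathcal C_k$, (14) gives $|\dot z'|\ge e^{(a-o(1))k^2}|\dot z|$. Since $c<0$ and $c-\chi'+\chi<0$, we also have $\max(|\dot x'|,|\hat y'|)\le|\dot z|$ for large $k$. So $A_k\mathcal C_k\subset\mathcal C_{k+1}$ for large $k$.

Fix a large $k_1$. Let $s_1\ge s_2\ge s_3$ be the singular values of $A_k\cdots A_{k_1}$, and put $\Theta=\sum_{i=k_1}^ki^2$. The three estimates give, as $k\to\infty$,
$$s_1\ge e^{(a-o(1))\Theta},\qquad s_2\ge s_3\ge e^{(c-o(1))\Theta},\qquad s_1s_2s_3=e^{(a+2c+o(1))\Theta}.$$
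The product formula forces all three lower bounds to be asymptotic equalities. The elapsed time is $(3+o(1))\Theta$. By (O1), the point is almost surely regular, with exponents
$$\lambda_1=a/3>0,\qquad\lambda_2=\lambda_3=c/3<0.$$

By the Fubini argument of Section 3, some choice of parameters gives these exponents at almost every point of $R\times J$. For $d>3$, multiply $F$ by $u\mapsto u/2$ on $[-1,1]^{d-3}$. Lemma 1 then gives the required diffeomorphism on any closed connected $d$-manifold. ∎

## 6. What remains open

The constructions use infinitely flat functions and exact cancellations. They do not decide the conjecture for real-analytic maps, or for typical members of generic families. We also do not know whether Theorem B holds on $\mathbb T^2$.

## References

[ABV] J. F. Alves, C. Bonatti, M. Viana, *SRB measures for partially hyperbolic systems whose central direction is mostly expanding*, Invent. Math. 140 (2000).

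[ADLP] J. F. Alves, C. L. Dias, S. Luzzatto, V. Pinheiro, *SRB measures for partially hyperbolic systems whose central direction is weakly expanding*, J. Eur. Math. Soc. 19 (2017).

[Ar] V. Araújo, *Sinks and sources for $C^1$ dynamics whose Lyapunov exponents have constant sign*, Osaka J. Math. 57 (2020).

[BB] J. Bahnmüller, T. Bogenschütz, *A Margulis–Ruelle inequality for random dynamical systems*, Arch. Math. 64 (1995).

[BCS] J. Buzzi, S. Crovisier, O. Sarig, *On the existence of SRB measures for $C^\infty$ surface diffeomorphisms*, Int. Math. Res. Not. (2023).

[BeBi] P. Berger, S. Biebler, *Emergence of wandering stable components*, J. Amer. Math. Soc. 36 (2023).

[BLT] X. Bai, W. Lin, X. Tian, *Pesin's entropy formula on attractors with continuous invariant splittings*, arXiv:2610.32820.

[BO] S. Ben Ovadia, *Hyperbolic SRB measures and the leaf condition*, Comm. Math. Phys. 387 (2021).

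[BOB] S. Ben Ovadia, D. Burguet, *Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms*, arXiv:2506.18238.

[Bo] J. Bochi, *Genericity of zero Lyapunov exponents*, Ergodic Theory Dynam. Systems 22 (2002).

[Bu] D. Burguet, *SRB measures for $C^\infty$ surface diffeomorphisms*, Invent. Math. 235 (2024).

[CDP] V. Climenhaga, D. Dolgopyat, Ya. Pesin, *Non-stationary non-uniform hyperbolicity: SRB measures for dissipative maps*, Comm. Math. Phys. 346 (2016).

[CLP] V. Climenhaga, S. Luzzatto, Ya. Pesin, *SRB measures and Young towers for surface diffeomorphisms*, arXiv:1904.00034.

[CV] E. Colli, E. Vargas, *Non-trivial wandering domains and homoclinic bifurcations*, Ergodic Theory Dynam. Systems 21 (2001).

[GGS] P. Guarino, P.-A. Guihéneuf, B. Santiago, *Dirac physical measures on saddle-type fixed points*, J. Dynam. Differential Equations 34 (2022).

[H] M. W. Hirsch, *Differential Topology*, Springer, 1976.

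[Ke] G. Keller, *Exponents, attractors and Hopf decompositions for interval maps*, Ergodic Theory Dynam. Systems 10 (1990).

[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge Univ. Press, 1995.

[KLNS] S. Kiriki, X. Li, Y. Nakano, T. Soma, *Abundance of observable Lyapunov irregular sets*, arXiv:2110.11727.

[KS] S. Kiriki, T. Soma, *Takens' last problem and existence of non-trivial wandering domains*, Adv. Math. 306 (2017).

[LS] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I*, Ann. of Math. 122 (1985).

[Pi] V. Pinheiro, *Lift and synchronization*, arXiv:1808.03375.

[PS] C. Pugh, M. Shub, *Ergodic attractors*, Trans. Amer. Math. Soc. 312 (1989).

[R1] D. Ruelle, *An inequality for the entropy of differentiable maps*, Bol. Soc. Brasil. Mat. 9 (1978).

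[R2] D. Ruelle, *Ergodic theory of differentiable dynamical systems*, Publ. Math. IHÉS 50 (1979).

[Sm] S. Smale, *Diffeomorphisms of the 2-sphere*, Proc. Amer. Math. Soc. 10 (1959).

[V] M. Viana, *Dynamics: a probabilistic and geometric perspective*, Doc. Math., Extra Vol. ICM 1998, I, 557–578.

[Y] L.-S. Young, *Some large deviation results for dynamical systems*, Trans. Amer. Math. Soc. 318 (1990).
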